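\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\title[Oort's conjecture when one Newton polygon is arbitrary]{Oort's conjecture about Newton polygons of curves when one polygon is arbitrary}
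\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Oort conjectured that if $\xi_1$ and $\xi_2$ are Newton polygons of smooth curves of genera $g_1$ and $g_2$ in characteristic $p$, then so is $\xi_1\oplus\xi_2$. We prove cases of this conjecture with no further hypothesis on $\xi_1$. Write $g_2-h$ for the $p$-rank of $\xi_2$. In every characteristic, the conjecture holds if $h\ge1$ and $g_2\ge 4hg_1+h^2$. In odd characteristic, it holds under the linear condition $g_2\ge C(g_1+h)$, where $C$ depends only on $p$ and a bound for the denominators of the slopes of $\xi_2$. In the second result, the strata of both summands may have codimension quadratic in the genus.

\noindent
MSC20: primary 11G20, 14H10, 14H40; secondary 11G10, 14H30, 14L05.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and $k=\overline{\FF}_p$. A symmetric Newton polygon \emph{occurs on $\cM_g$} if it is the Newton polygon of a smooth projective connected curve of genus $g$ over $k$. The polygon $\xi_1\oplus\xi_2$ is formed by adding the multiplicities of the slopes of $\xi_1$ and $\xi_2$.

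\begin{conjecture}[{Oort \cite[Conjecture~8.5.7]{Oo05}}]\label{Coort}
If $\xi_1$ occurs on $\cM_{g_1}$ and $\xi_2$ occurs on $\cM_{g_2}$, then $\xi_1\oplus\xi_2$ occurs on $\cM_{g_1+g_2}$.
\end{conjecture}

The closest earlier results join two curves at a node and then smooth the node by a dimension count. They need information about the family in which each curve moves. Pries showed that one can add an ordinary summand to a polygon whose stratum in $\cM_g$ has the expected dimension \cite[Theorem~6.4]{Pr19}. She proved the conjecture when $\xi_1$ has slopes $1/g_1$ and $1-1/g_1$ and $\xi_2$ is the polygon of a supersingular elliptic curve. She used this to realize all polygons of $p$-rank at least $g-4$ \cite[Proposition~3.3, Theorem~4.3]{Pr23}. Li, Mantovan, Pries and Tang obtained many further cases for cyclic covers of $\PP^1$, by counting dimensions in unitary Shimura varieties \cite{LMPT}.

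The conjecture itself assumes nothing of this kind. The curve realizing $\xi_1$ may be an isolated point of an intersection whose expected dimension is very negative. The work of Urbanik and Yang \cite{UY} on the supersingular locus suggests that, for large $p$, such curves seldom move in families.

This paper proves cases of Conjecture~\ref{Coort} in which $\xi_1$ is arbitrary. The \emph{defect} of a Newton polygon in dimension $g$ is $g$ minus its $p$-rank. The first result is uniform in $p$.

\begin{theorem}\label{Tuniform}
Let $p$ be any prime. Suppose $\xi_1$ occurs on $\cM_{g_1}$, with $g_1\ge1$. Let $\xi_2$ be any symmetric Newton polygon in dimension $g_2$ with defect $h\ge1$. If
\[g_2\ \ge\ 4hg_1+h^2,\]
then $\xi_1\oplus\xi_2$ occurs on $\cM_{g_1+g_2}$.
\end{theorem}

In the main result, the defects of both summands can be proportional to the genus.

\begin{theorem}\label{Tlinear}
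Let $p$ be odd and $N\ge2$. There is a constant $C=C(p,N)$ with the following property. Suppose $\xi_1$ occurs on $\cM_{g_1}$, with $g_1\ge1$. Let $\xi_2$ be any symmetric Newton polygon in dimension $g_2$ with defect $h$, whose slopes have denominators at most $N$. If
\[g_2\ \ge\ C(g_1+h),\]
then $\xi_1\oplus\xi_2$ occurs on $\cM_{g_1+g_2}$.
\end{theorem}

The denominators of $\xi_1$ are not restricted, and neither theorem assumes that $\xi_2$ occurs. The stratum of $\xi_1\oplus\xi_2$ in $\cA_g$ can have codimension of order $g^2$, far beyond $\dim\cM_g$; see Remark~\ref{Rcodim}.

These results do not prove Conjecture~\ref{Coort} in full. They require a large ordinary part in $\xi_2$, so they produce no new supersingular curves. They do show that the conjecture holds after adding an ordinary summand, and that a summand of linear size is enough when $p$ is odd and one of the two polygons has bounded denominators (Corollary~\ref{Cstable}).

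Here is the method. Fix a curve $X$ with polygon $\xi_1$. We never deform $X$, and work only with its covers, so that $\Jac(X)$ is always an isogeny factor. In Section~\ref{Snodal} we attach $h$ supersingular elliptic curves to a cover of $X$ with ordinary Prym variety, and join them to each other by nodes. The deformations of this nodal cover map smoothly onto the deformation space of a superspecial abelian variety of dimension $h$, where every symmetric polygon appears. In Section~\ref{Scyclic} we use cyclic covers of $X$ whose signature forces one chosen pair of slopes to appear with large multiplicity. This gives the multiplicities in Theorem~\ref{Tlinear} up to a bounded error. In Section~\ref{Sapp}, Theorem~\ref{Tuniform} corrects the error at linear cost.

\section{Notation and background}

\subsection{Newton polygons}

A Newton polygon \emph{in dimension $g$} is a symmetric Newton polygon of height $2g$.

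\begin{notation}\label{Neta}
Let $ord$ and $ss$ be the polygons of an ordinary and a supersingular elliptic curve. Put $\eta_{1/2}=ss$. For $\lambda=a/b\in(0,1/2)$ in lowest terms, let $\eta_\lambda$ have slopes $\lambda$ and $1-\lambda$, each with multiplicity $b$. We write $ord^*$ for an ordinary summand whose size is determined by the genus.
\end{notation}

Every symmetric polygon is a sum of copies of $ord$ and of the $\eta_\lambda$. Newton strata are locally closed. So a smooth curve, or a cover of a fixed curve, which is defined over an extension field of $k$ can be specialized to one over $k$ with the same Newton polygon. We use this without further comment.

Fix a supersingular elliptic curve $E$ over $k$. Let $R_h$ be the universal equicharacteristic deformation ring of $E^h$ with its product polarization. It is a power series ring in $h(h+1)/2$ variables. By the Serre--Tate theorem, it also classifies deformations of the polarized $p$-divisible group $E^h[p^\infty]$. We need the following case of Grothendieck's conjecture.

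\begin{theorem}[Oort \cite{Oo00,Oo01}]\label{Tgroth}
Every Newton polygon in dimension $h$ is the polygon of the fiber of the universal deformation at some point of $\Spec R_h$.
\end{theorem}

A first-order deformation of a principally polarized abelian variety $A$ is determined by its \emph{Kodaira--Spencer form}. This is a symmetric bilinear form on the space $\omega_A$ of invariant differentials, and every such form arises. The next lemma is the standard computation of the derivative of the Hasse--Witt matrix; compare \cite{Ko75}.

\begin{lemma}\label{Lordinary}
Let $H$ be an orthogonal direct factor of the $p$-divisible group of a principally polarized abelian scheme over $k[[s]]$. Suppose that, at $s=0$, the Kodaira--Spencer form is nondegenerate on the kernel of the Cartier operator on $\omega_H$. Then the generic fiber of $H$ is ordinary.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the de Rham module of $H$. Let $\omega$ be its Hodge submodule and $D$ the image of Frobenius. Both are Lagrangian, and $D$ is horizontal. We must show that $\omega\to\mathcal H/D$ has nonzero determinant. At $s=0$ its kernel is $U=\omega\cap D$, the kernel of the Cartier operator. Its cokernel is $\mathcal H/(\omega+D)=U^\vee$. The derivative $U\to U^\vee$ is induced by the connection, so it is the Kodaira--Spencer form. Thus the determinant is a unit times $s^{\dim U}$.
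\end{proof}

\subsection{Jacobians of nodal curves}\label{Sraynaud}

Let $R$ be a power series ring over $k$. Let $\cY/R$ be a projective family of connected nodal curves with smooth generic fiber. The formal completion of $\Pic^0(\cY/R)$ is an extension of a principally polarized abelian scheme $B$ by a torus \cite[Chapters II and III]{FC}. We call $B$ the \emph{abelian part}. Its closed fiber is the Jacobian of the normalization of the closed fiber of $\cY$. Over an Artinian quotient of $R$ on which certain nodes persist, $B$ is unchanged by normalizing those nodes.

If the fiber $\cY_s$ at $s\in\Spec R$ is smooth, then its Newton polygon is that of $B_s$ plus $ord^*$. Indeed, the extension of $B_s[p^\infty]$ by the $p$-divisible group of the torus is a $p$-divisible subgroup of $\Jac(\cY_s)[p^\infty]$ of full dimension, so the quotient is \'etale.

A $p$-divisible group $H$ over $R$ has a canonical filtration $H^{\mu}\subset H^0\subset H$ in which $H^\mu$ is multiplicative, $H/H^0$ is \'etale, and $H^{ll}=H^0/H^\mu$ has local-local closed fiber. A principal polarization of $H$ induces one of $H^{ll}$. In that case, at each point of $\Spec R$, the polygons of $H$ and $H^{ll}$ differ by an ordinary summand.

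The following lemma is the algebraic form of Fay's formula for a separating node \cite[Chapter III]{Fay}.

\begin{lemma}\label{Lnode}
Let $C_1,C_2$ be smooth curves of positive genus, joined by identifying $P_1\in C_1$ with $P_2\in C_2$. Let $\theta$ be the Kodaira--Spencer form of a first-order deformation that smooths the node. Fix local parameters at $P_1$ and $P_2$. Then there is $c\ne0$ such that
\[\theta(\omega_1,\omega_2)=c\,\omega_1(P_1)\,\omega_2(P_2)\qquad\text{for all }\omega_i\in H^0(C_i,\Omega^1).\]
\end{lemma}

\begin{proof}
Work on the universal deformation, where the node has equation $zw=q$. Quadratic differentials correspond to $1$-forms on the base with a logarithmic pole along $q=0$. The residue at the node is, up to sign, the coefficient of $dq/q$. The Kodaira--Spencer map of the Jacobian is multiplication of differentials.

Extend each $\omega_i$ so that, over $q=0$, it vanishes on the other component. Near the node the extensions are $az\,dz/z$ and $bw\,dw/w$, with $a(0)=\omega_1(P_1)$ and $b(0)=\omega_2(P_2)$. Their product is $q\phi$ for a quadratic differential $\phi$ which is locally $-ab\,(dz/z)^2$. At the closed point, the corresponding $1$-form is $\pm a(0)b(0)\,dq$.
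\end{proof}

\subsection{Deformations of covers}\label{Spatch}

Let $\cD/R$ be a projective family of nodal curves with closed fiber $D_0$. Let $Y_0\to D_0$ be finite, flat, and \'etale outside a finite set $\Sigma\subset Y_0$ lying over smooth points of $D_0$. By formal patching, a finite flat lift $\pi\colon\cY\to\cD$ is equivalent to a choice of finite flat lifts of the completed local rings at the points of $\Sigma$; see \cite{HS}. (The \'etale part lifts uniquely over each Artinian quotient, the local lifts glue to it, and the resulting formal cover is algebraic by Grothendieck's existence theorem.)

Suppose $\nu\in\Sigma$ is a node both of whose branches are \'etale over $D_0$. Let $x$ be a local coordinate at its image. At $\nu$ we always use the lift
\begin{equation}\label{Enode}
zw=q_\nu,\qquad x=z+w,
\end{equation}
where $q_\nu$ is one of the variables of $R$.

In both applications, $\Pic^0(\cD/R)$ is the constant abelian scheme $\Jac(X)$, and the degree $n$ of $\pi$ is prime to $p$. The self-adjoint idempotent $n^{-1}\pi^*\pi_*$ then gives an orthogonal decomposition
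\begin{equation}\label{Esplit}
B[p^\infty]=\Jac(X)[p^\infty]\times H .
\end{equation}
In particular, $H$ is principally polarized.

\section{Nodal covers of a fixed curve}\label{Snodal}

In this section $p$ is any prime, and $X/k$ is a smooth curve of genus $\gamma\ge1$ with Newton polygon $\xi_1$.

\subsection{Covers with ordinary Prym variety}

\begin{proposition}\label{Pordinary}
Let $n\ge2$ be prime to $p$, and let $m\ge0$. Then $X$ has a smooth connected cover of degree $n$ and genus $\gamma+(n-1)(2\gamma-1)+m$ whose Newton polygon is $\xi_1\oplus ord^*$.
\end{proposition}

\begin{proof}
Take copies $X_1,\dots,X_n$ of $X$. For each $j\ge2$, choose $\gamma$ points of $X$ that impose independent conditions on $H^0(X,\Omega^1)$, and glue $X_1$ to $X_j$ above each of them. Glue $X_1$ to $X_2$ above $m$ further points. Choose all these points to be distinct. The result is a connected nodal cover of $X$ with the required degree and arithmetic genus. Deform it over $R=k[[(q_\nu)_\nu]]$ using \eqref{Enode}.

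Suppose the node $\nu$ joins $X_1$ to $X_j$ above $x$. Let $\theta_\nu$ be the Kodaira--Spencer form of $B$ in the direction $\partial/\partial q_\nu$. It is a form on $H^0(X,\Omega^1)^n$. To compute it, normalize all other nodes. What remains is a deformation of the double cover $X_1\cup X_j$ of $X$, together with $n-2$ constant copies of $X$.

Differentials on $X_1\cup X_j$ pulled back from $X$ are horizontal, so they lie in the radical of $\theta_\nu$. This determines the two diagonal blocks of $\theta_\nu$ from the off-diagonal block, which is given by Lemma~\ref{Lnode}. Hence
\[\theta_\nu=c_\nu\, v_\nu\otimes v_\nu,\qquad c_\nu\ne0,\qquad v_\nu(\omega_1,\dots,\omega_n)=\omega_1(x)-\omega_j(x).\]

At the closed point, the factor $H$ in \eqref{Esplit} has $\omega_H=\{(\omega_j):\sum\omega_j=0\}$. The $v_\nu$ span the dual of this space: a tuple killed by all of them has equal entries, and $p\nmid n$. So some of the $v_\nu$ restrict to a basis of $U^\vee$, where $U\subset\omega_H$ is the kernel of the Cartier operator. Therefore the discriminant of $\sum a_\nu\theta_\nu$ on $U$ is a nonzero polynomial in the $a_\nu$.

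Choose $a_\nu\in k^\times$ at which this polynomial does not vanish, and set $q_\nu=a_\nu s$. The generic fiber over $k[[s]]$ is smooth. Its polygon is $\xi_1\oplus ord^*$ by Lemma~\ref{Lordinary} and Section~\ref{Sraynaud}.
\end{proof}

\subsection{Adding an arbitrary Newton polygon}

\begin{proof}[Proof of Theorem~\ref{Tuniform}]
Write $\gamma=g_1$ and $\xi_2=\eta\oplus ord^*$, with $\eta$ in dimension $h$. Choose $n\in\{2h,2h+1\}$ prime to $p$. Then
\[(n-1)(2\gamma-1)+h+h^2\ \le\ 4h\gamma+h^2-h\ \le\ g_2 .\]
So we can write $g_2=(n-1)(2\gamma-1)+h+h^2+m$ with $m\ge0$. Let $Y_1\to X$ be the cover given by Proposition~\ref{Pordinary} for these $n$ and $m$. It is separable, so it is \'etale above some point $x_0$.

\emph{The nodal cover.} Let $\cD$ be the blow-up of $X\times\Spec k[[t]]$ at $(x_0,0)$. Its closed fiber $D_0$ consists of $X$ and $\PP^1$, with $x_0$ identified with $\infty$. Take copies $E_1,\dots,E_h$ of $E$, each with a separable map of degree $2$ to $\PP^1$ that is \'etale above $\infty$. If $n=2h+1$, also take one copy of $\PP^1$ with the identity map. Glue the $n$ points above $\infty$ to the $n$ points of $Y_1$ above $x_0$.

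For each pair $i<j$, create \emph{two} more nodes joining $E_i$ to $E_j$. Each of these nodes identifies two points having the same image in $\PP^1\setminus\{\infty\}$. Choose these images to be distinct and to avoid the branch points.

The result $Y_0$ is a finite flat cover of $D_0$ of degree $n$, \'etale above the node of $D_0$. Its dual graph has first Betti number $2h+h(h-1)-h=h^2$. So its arithmetic genus is $g(Y_1)+h+h^2=g_1+g_2$.

\emph{The deformation.} Let
\[R=k[[\,t,\ u_1,\dots,u_h,\ (q_\nu)_\nu\,]],\]
where $\nu$ runs over the nodes joining two of the $E_i$. Apply Section~\ref{Spatch} with the following local lifts. At $\nu$ use \eqref{Enode}. At the ramification points of $Y_1$ use the constant lift. At those of $E_i$, use the lift induced by an extension of $E_i\to\PP^1$ to the universal deformation of $E_i$ over $k[[u_i]]$. Such an extension exists because a line bundle of degree $2$ and its sections lift. This gives a family $\cY/R$, whose fibers are smooth wherever $t\prod_\nu q_\nu\ne0$.

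The closed fiber of $H$ in \eqref{Esplit} is the product of $E^h[p^\infty]$ and the $p$-divisible group of the Prym variety of $Y_1\to X$. The latter is ordinary. Hence $H^{ll}$ is a polarized deformation of $E^h[p^\infty]$, and is classified by a local homomorphism $\beta\colon R_h\to R$.

\emph{The tangent map of $\beta$.} Let $e_i$ be a nonzero differential on $E_i$. We write tangent vectors of $R_h$ as symmetric matrices in the basis $e_1,\dots,e_h$. As in Proposition~\ref{Pordinary}, we compute in each coordinate direction by normalizing the nodes that persist. In the directions $\partial/\partial u_i$ and $\partial/\partial q_\nu$, the component $Y_1$ splits off and is constant.
\begin{itemize}
\item The image of $\partial/\partial u_i$ has a single nonzero entry, in position $(i,i)$.
\item If $\nu$ joins $E_i$ to $E_j$, the image of $\partial/\partial q_\nu$ is supported in the $2\times2$ block with indices $i,j$. Its $(i,j)$ entry is nonzero by Lemma~\ref{Lnode}, because $e_i$ and $e_j$ vanish nowhere.
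\end{itemize}
These images span all symmetric matrices. The direction $\partial/\partial t$ was not used. Since each pair $i<j$ has two nodes, the images still span when any one $\partial/\partial q_\nu$ is omitted.

\emph{Conclusion.} It follows that $R$ is a power series ring over $R_h$, and that any one element among $t$ and the $q_\nu$ can be taken as one of its variables. By Theorem~\ref{Tgroth}, there is a prime $\mathfrak p\subset R_h$ at which the Newton polygon is $\eta$. Then $\mathfrak pR$ is a prime lying over $\mathfrak p$, and it contains neither $t$ nor any $q_\nu$. So the fiber of $\cY$ at $\mathfrak pR$ is smooth of genus $g_1+g_2$. By Section~\ref{Sraynaud} and \eqref{Esplit}, its Newton polygon is $\xi_1\oplus\eta\oplus ord^*=\xi_1\oplus\xi_2$.
\end{proof}

\section{Cyclic covers of a fixed curve}\label{Scyclic}

In this section $p$ is odd. Again $X/k$ is a smooth curve of genus $\gamma\ge1$ with Newton polygon $\xi_1$.

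The signature of a cyclic cover gives a lower bound for its Newton polygon, called the $\mu$-ordinary polygon \cite{Mo04}. The idea of using this bound to produce non-ordinary curves goes back to Bouw \cite{Bo01} and is central in \cite{LMPT}. We need the bound to be attained by the Prym variety when $X$ is fixed and arbitrary.

\subsection{The Newton polygon of the generic cover}

\begin{notation}\label{Ncyclic}
Let $\ell\ne p$ be an odd prime and $G=(\ZZ/\ell)^\times$. Let $f$ be the order of $p$ in $G$. Fix integers $n_i\ge4\gamma$, for $i\in G$, with $\sum_i in_i\equiv0\pmod\ell$. Let $\{\cdot\}$ denote the fractional part, and put
\[r=\sum_{i\in G}n_i,\qquad \rho=2\gamma-2+r,\qquad d_j=\gamma-1+\sum_{i\in G}n_i\{ij/\ell\}\quad(j\in G).\]
\end{notation}

Let $K$ be a separable closure of $k(X^r)$, and let $x_1,\dots,x_r\in X(K)$ be the coordinates of the generic point. Give each $x_\nu$ a label $i_\nu\in\{1,\dots,\ell-1\}$, using the label $i$ exactly $n_i$ times. Since $\Jac(X)(K)$ is $\ell$-divisible, there is $\varphi\in K(X)$ whose divisor is congruent to $\sum i_\nu x_\nu$ modulo $\ell$. Let $Y/K$ be the smooth cover $y^\ell=\varphi$. Its genus is $\gamma+(\ell-1)\rho/2$.

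For $j\in G$, let $\Omega_j\subset H^0(Y,\Omega^1)$ and $H_j\subset H^1_{dR}(Y/K)$ be the eigenspaces on which the Galois group acts as it does on $y^{-j}$. Riemann--Roch gives $\dim\Omega_j=d_j$, and so $\dim H_j=d_j+d_{-j}=\rho$. The cup product pairs $H_j$ perfectly with $H_{-j}$, and the annihilator of $\Omega_j$ is $\Omega_{-j}$.

Call a subspace $A\subset H_j$ \emph{transverse} if $A\cap\Omega_j=0$ or $A+\Omega_j=H_j$.

\begin{lemma}\label{Ltransverse}
Every subspace of $H_j$ that is stable under the Gauss--Manin connection $\nabla$ is transverse.
\end{lemma}

\begin{proof}
Fix a separating function $z\in k(X)$. Then $z_\nu=z-z(x_\nu)$ is a uniformizer at $x_\nu$. A nonzero $\omega\in\Omega_j$ has an expansion
\[\omega=z_\nu^{\,o_\nu(\omega)-\{ji_\nu/\ell\}}(c_0+c_1z_\nu+\cdots)\,dz,\qquad c_0\ne0,\quad o_\nu(\omega)\in\ZZ_{\ge0}.\]
Let $\partial_\nu$ be the derivation $\partial/\partial z(x_\nu)$ of $K$. Extend it to $K(Y)$ so that it kills $k(X)$. It is regular on $Y$ except at the point above $x_\nu$. There it differs from a regular lift by $-d/dz$. The \v Cech description of $\nabla_\nu=\nabla(\partial_\nu)$ gives two facts.
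\begin{enumerate}
\item[(a)] For nonzero $\omega'\in\Omega_{-j}$, the pairing $\langle\nabla_\nu\omega,\omega'\rangle$ is, up to sign, the residue of $\omega\omega'/dz$ at the point above $x_\nu$. It is nonzero exactly when $o_\nu(\omega)=o_\nu(\omega')=0$.
\item[(b)] If $o_\nu(\omega)\ge1$, then $\omega/dz$ is regular above $x_\nu$. So $\nabla_\nu\omega$ is the class of the regular form $\partial_\nu(\omega/dz)\,dz$.
\end{enumerate}

Suppose $A\subset H_j$ is stable and not transverse. Its annihilator $A'\subset H_{-j}$ is stable, and both $A\cap\Omega_j$ and $A'\cap\Omega_{-j}$ are nonzero. Since $K$ is infinite, we can choose $\omega\in A\cap\Omega_j$ and $\omega'\in A'\cap\Omega_{-j}$ that minimize every $o_\nu$ on these spaces.

We have $\langle\nabla_\nu\omega,\omega'\rangle=0$, so (a) gives $o_\nu(\omega)+o_\nu(\omega')\ge1$ for every $\nu$. The product $\omega\omega'$ descends to a nonzero quadratic differential on $X$, whose order at $x_\nu$ is $o_\nu(\omega)+o_\nu(\omega')-1$. Thus it is regular and has $4\gamma-4$ zeros. Hence $o_\nu(\omega)+o_\nu(\omega')=1$ for all but at most $4\gamma-4$ indices $\nu$.

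Since $p$ is odd, there is $b\in\{1,2\}$ with $p\nmid b(\ell-b)$. At least $4\gamma$ indices satisfy $ji_\nu\equiv b\pmod\ell$. Choose one of them with $o_\nu(\omega)+o_\nu(\omega')=1$.

If $o_\nu(\omega)=1$, then the leading exponent of $\omega$ is $(\ell-b)/\ell$, which is nonzero in $k$. By (b), $\nabla_\nu\omega$ is then a nonzero element of $A\cap\Omega_j$ with $o_\nu=0$. This contradicts minimality. If $o_\nu(\omega')=1$, then the leading exponent of $\omega'$ is $b/\ell$, and the same argument applies to $A'$.
\end{proof}

\begin{proposition}\label{Pcyclic}
The Newton polygon of $Y$ is $\xi_1\oplus\mu$, where $\mu$ is defined as follows. For each coset $O$ of $\langle p\rangle$ in $G$ and each integer $1\le u\le\rho$, it contains the slope
\[\#\{j\in O: d_j\ge u\}/f\]
with multiplicity $f$.
\end{proposition}

\begin{proof}
Let $M$ be the crystalline $H^1$ of $Y$ over $\overline K$. Its invariant part has polygon $\xi_1$. The other eigenspaces $M_j$ have rank $\rho$. Frobenius $F\colon M_j\to M_{pj}$ has $d_j$ elementary divisors equal to $p$, and the others are equal to $1$.

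Fix $1\le x\le\rho$ and put $w_j(x)=\max(0,x+d_j-\rho)$. Then
\[\phi_j=p^{-w_j(x)}\textstyle\bigwedge^xF\colon\ \bigwedge^xM_j\to\bigwedge^xM_{pj}\]
is integral. For a transverse subspace $A\subset H_j$ of dimension $x$, define
\[\Phi(A)=\begin{cases}F(A^{(p)})&\text{if }A\cap\Omega_j=0,\\ V^{-1}(A^{(p)})&\text{if }A+\Omega_j=H_j.\end{cases}\]

Choose a basis of $M_j$ whose reduction is adapted to both $A$ and $\Omega_j$. Apply $F/p$ to the basis vectors that reduce into $\Omega_j$, and apply $F$ to the others. This yields a basis of $M_{pj}$. In these bases one sees that $\Phi(A)$ has dimension $x$, and that the reduction of $\phi_j$ sends $\bigwedge^xA$ onto $\bigwedge^x\Phi(A)$.

The subspace $A^{(p)}$ is horizontal for the canonical connection on $H_j^{(p)}$, and the maps $F$ and $V$ are horizontal. So $\Phi(A)$ is stable under $\nabla$. By Lemma~\ref{Ltransverse} it is again transverse. Thus $\Phi$ can be iterated indefinitely, starting from any transverse subspace of dimension $x$.

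Consequently, the composite of the $\phi_j$ around a coset $O$ is not nilpotent modulo $p$, so it has a slope equal to $0$. This says that, for $j_0\in O$, the sum of the $x$ smallest slopes of $F^f$ on $M_{j_0}$ is $\sum_{j\in O}w_j(x)$. Taking differences in $x$ shows that the $x$th slope is $\#\{j\in O:d_j\ge\rho+1-x\}$. Dividing by $f$ gives the slopes of $F$ on $\bigoplus_{j\in O}M_j$, each with multiplicity $f$.
\end{proof}

\subsection{Adding many copies of one slope}

\begin{proposition}\label{Pslope}
Let $\lambda\in(0,1/2]$ be rational. There are positive integers $M_\lambda$ and $C_\lambda$, depending only on $p$ and $\lambda$, such that the following holds. For every $X$ as above and every integer $s\ge0$, there is a smooth curve of genus at most $C_\lambda(\gamma+s)$ with Newton polygon
\[\xi_1\oplus\eta_\lambda^{\,sM_\lambda}\oplus ord^*.\]
\end{proposition}

\begin{proof}
Let $f$ be eight times the denominator of $\lambda$. By Zsigmondy's theorem, there is a prime $\ell$ modulo which $p$ has order $f$. Since $f$ is even, $-1\in\langle p\rangle$. Since $\lambda\le1/2$, there is a set $S\subset\langle p\rangle$ of size $\lambda f$ with $S\cap(-S)=\emptyset$.

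For a function $n\colon G\to\QQ$, put
\[(Tn)(j)=\sum_{i\in G}n_i\bigl(\{ij/\ell\}-\tfrac12\bigr).\]
The operator $T$ kills even functions. It sends an odd character $\chi$ to $B_{1,\chi}\,\overline\chi$, and the Bernoulli number $B_{1,\chi}$ is nonzero for odd $\chi$ \cite[Chapter 4]{Wa}. So $T$ is invertible on odd functions. After clearing denominators, we obtain an integer $M\ge1$ and an odd function $n^0\colon G\to\ell\ZZ$ with
\[Tn^0=M(\mathbf 1_S-\mathbf 1_{-S}).\]

Set $n_i=4\gamma+s(n_i^0+|n_i^0|)$. These integers satisfy the conditions in Notation~\ref{Ncyclic}. The function $4\gamma+s|n^0|$ is even, so
\[d_j=\rho/2+(Tn)(j)=\rho/2+sM\bigl(\mathbf 1_S(j)-\mathbf 1_{-S}(j)\bigr).\]

Apply Proposition~\ref{Pcyclic}. On a coset other than $\langle p\rangle$, the $d_j$ are constant, so the slopes are $0$ and $1$. On $\langle p\rangle$, the slope is $\lambda$ for $\rho/2<u\le\rho/2+sM$. It is $1-\lambda$ for $\rho/2-sM<u\le\rho/2$. For all other $u$ it is $0$ or $1$.

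Thus $\mu=\eta_\lambda^{sM_\lambda}\oplus ord^*$, where $M_\lambda$ is $Mf$ divided by the dimension of $\eta_\lambda$. The genus $\gamma+(\ell-1)\rho/2$ is an affine function of $\gamma$ and $s$ whose coefficients depend only on $p$ and $\lambda$.
\end{proof}

\section{Applications}\label{Sapp}

\subsection{Oort's conjecture under a linear condition}

\begin{proof}[Proof of Theorem~\ref{Tlinear}]
Let $\Lambda$ be the finite set of rational numbers in $(0,1/2]$ with denominator at most $N$. Write
\[\xi_2=ord^*\oplus\bigoplus_{\lambda\in\Lambda}\eta_\lambda^{\,s_\lambda M_\lambda+r_\lambda},\qquad 0\le r_\lambda<M_\lambda .\]
Note that $s_\lambda\le h$. Start with a curve realizing $\xi_1$. Apply Proposition~\ref{Pslope} once for each $\lambda\in\Lambda$, each time to the curve produced in the preceding step. This gives a smooth curve of genus $g'\le C_1(g_1+h)$ with Newton polygon
\[\xi'=\xi_1\oplus\bigoplus_{\lambda\in\Lambda}\eta_\lambda^{\,s_\lambda M_\lambda}\oplus ord^*,\]
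where $C_1$ depends only on $p$ and $N$.

The remaining polygon $\eta=\bigoplus_\lambda\eta_\lambda^{r_\lambda}$ has dimension at most $C_2=N\sum_\lambda M_\lambda$. The polygon $\xi'\oplus\eta\oplus ord^*$ occurs in every genus
\[g\ \ge\ (4C_2+1)g'+C_2^2 .\]
This follows from Theorem~\ref{Tuniform} applied to $\xi'$, or from Proposition~\ref{Pordinary} with $n=2$ if $\eta$ is empty. Take $C=(4C_2+1)C_1+C_2^2$. If $g_2\ge C(g_1+h)$, then $g=g_1+g_2$ lies in this range. In that genus, $\xi'\oplus\eta\oplus ord^*$ equals $\xi_1\oplus\xi_2$.
\end{proof}

\subsection{The conjecture up to an ordinary summand}

\begin{corollary}\label{Cstable}
Suppose $\xi_1$ occurs on $\cM_{g_1}$, with $g_1\ge1$, and let $\xi_2$ be any Newton polygon in dimension $g_2\ge1$. Then $\xi_1\oplus\xi_2\oplus ord^e$ occurs on $\cM_{g_1+g_2+e}$ in each of these cases:
\begin{enumerate}
\item $p$ is any prime and $e\ge4g_1g_2+g_2^2$;
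\item $p$ is odd, the slopes of $\xi_2$ have denominators at most $N$, and $e\ge C(p,N)(g_1+g_2)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The defect of $\xi_2\oplus ord^e$ is at most $g_2$. Apply Theorems~\ref{Tuniform} and~\ref{Tlinear} to this polygon. If $\xi_2$ is ordinary in (1), use Proposition~\ref{Pordinary} with $n\in\{2,3\}$ instead.
\end{proof}

\begin{remark}\label{Rcodim}
The supersingular locus of $\cA_h$ has codimension $\lfloor(h+1)^2/4\rfloor$, and adding an ordinary summand does not change the codimension of a Newton stratum \cite{Oo01}. In Theorem~\ref{Tlinear}, take $\xi_1=ss^{g_1}$, for example the polygon of a Hermitian curve. Take $\xi_2=ss^{g_1}\oplus ord^*$ with $g_2$ as small as the theorem allows. Then the strata of $\xi_1$, $\xi_2$ and $\xi_1\oplus\xi_2$ all have codimension of order $(g_1+g_2)^2$. In \cite[Proposition~3.3]{Pr23}, the codimension is $g+1$.

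By Riemann--Hurwitz, a separable cover of $X$ of degree at least $2$ has genus at least $2g_1-1$. So, among constructions by covers of $X$, the linear dependence on $g_1$ is optimal up to the constant.
\end{remark}

\begin{example}
For the slope $1/2$, the constants can be small. Let $p\equiv5\pmod6$, and suppose $\xi_1$ occurs on $\cM_{g_1}$, with $g_1\ge1$. In Proposition~\ref{Pcyclic}, take $\ell=3$, $n_1\ge4g_1$ and $n_2=n_1+3a$. Then $f=2$, $d_1-d_2=a$, and $\rho=2g_1-2+2n_1+3a$. Hence $\xi_1\oplus ss^a\oplus ord^b$ occurs for every $a\ge0$ and every even $b\ge2a+10g_1$.
\end{example}

\end{document}
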